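\documentclass[a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ol}{\overline}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Sharp well-posedness for the Benjamin--Ono hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}
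\keywords{Benjamin--Ono hierarchy --- low regularity global well-posedness --- gauge-transformation --- modulation spaces}

\begin{document}

\begin{abstract}
We show that every equation of the Benjamin--Ono hierarchy on the line is globally well-posed in $H^s(\R)$ for $s>-\frac12$, and in the modulation spaces $M_{2,p}(\R)$ for $2\le p<\infty$, with no restriction on the size of the data. The Sobolev range is optimal: each equation is ill-posed for $s\le-\frac12$, with norm inflation at the endpoint. Beyond the Benjamin--Ono equation itself, earlier results covered the third-order equation down to $L^2$ and the fourth-order equation for $s>\frac72$.

As in Adams' work on the dNLS hierarchy, the same gauge-transformations serve all equations at once. We construct the propagator from the dissipative operator in G\'erard's explicit formula, and show that it depends continuously on rough data.
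\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

The Benjamin--Ono (BO) equation
\begin{equation}\label{eq:bo}
\begin{cases}
\partial_tu=\partial_x(|D|u-u^2)\\
u(t=0)=u_0
\end{cases}
\end{equation}
for a real-valued function $u$ models long internal waves in a deep stratified fluid~\cite{Benjamin,Ono}. Its Cauchy problem cannot be solved by a direct contraction argument in any Sobolev space~\cite{MST}. The obstruction is the part of $u\partial_xu$ in which the first factor has low frequency and the second has high frequency. Tao~\cite{Tao} removed this interaction by a gauge-transformation, which in essence is
\begin{equation}\label{eq:gauge}
u\mapsto e^{-iF}\Pi u,\qquad \partial_xF=u,
\end{equation}
where $\Pi$ is the projection onto positive frequencies.

Equation~\eqref{eq:bo} is completely integrable~\cite{BK,Nakamura}. Its conserved quantities $E_n$ generate a sequence of nonlocal equations of order $n+1$, called \emph{the BO hierarchy}~\cite{FF}. All of them are scaling critical in $\dot H^{-1/2}$. For~\eqref{eq:bo} well-posedness is known in the whole subcritical range~\cite{KLV}. For the next two equations the known results stop well short of this range, and we are not aware of any well-posedness theorem on the line for those of order five and higher.

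For the derivative nonlinear Schr\"odinger (dNLS) equation, Adams~\cite{Adams} discovered that the gauge-transformation of the first equation also removes the bad terms from every other member of the hierarchy. Combining this with the continuity of the transformation on modulation spaces, among others, he treated all equations simultaneously. The aim of this paper is to determine the well-posedness threshold of the BO hierarchy in Sobolev spaces. Following~\cite{Adams}, we also use the continuity of the gauge to treat modulation spaces.

We will see that~\eqref{eq:gauge} likewise removes the bad terms at every order. The remainder is caused only by the projections $\Pi$. Instead of estimating it in Bourgain spaces, we construct the propagator directly. To do so we use the dissipative operator from G\'erard's explicit formula~\cite{Gerard,GH} and a second gauge-transformation, due to Killip, Laurens and Vi\c{s}an~\cite{KLV}, which is also the same for all equations.

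\subsection{Notation and function space properties}\label{sec:notation}

We write $\hat f(\xi)=\int e^{-ix\xi}f\dd x$, $D=-i\partial_x$ and $\ip fg=\int f\ol g\dd x$. A norm without index is the $L^2$ norm or the corresponding operator norm. For $\kappa\ge1$ let
\[
\norm f_{s,\kappa}=\norm{(|D|+\kappa)^sf},\qquad \norm f_{H^s}=\norm f_{s,1},\qquad H^\infty=\textstyle\bigcap_sH^s .
\]
The real-valued elements of $H^s=H^s(\R)$ form the space $H^s_\R$. With $\Box_k=1_{[k,k+1)}(D)$ the modulation space $M_{2,p}$ is normed by $\norm f_{M_{2,p}}=\norm{(\norm{\Box_kf})_k}_{\ell^p(\Z)}$. For $2\le p<\infty$ it contains $L^2$ as a dense subspace, and by H\"older's inequality it embeds into $H^s$ for $s<\frac1p-\frac12$.

Let $\Pi=1_{[0,\infty)}(D)$, $\Pi_-=1-\Pi$, $H^s_+=\Pi H^s$, $L^2_+=H^0_+$ and $u_+=\Pi u$. A real function satisfies $u=2\re u_+$. Toeplitz operators are denoted by $T_bf=\Pi(bf)$. Each $f\in L^2_+$ extends holomorphically to the upper half-plane $\C_+$ by
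\[
f(z)=\frac1{2\pi}\int_0^\infty e^{iz\xi}\hat f(\xi)\dd\xi=\frac1{2\pi i}\int_\R\frac{f(x)}{x-z}\dd x=\ip f{k_z},
\]
where $k_z(x)=\frac i{2\pi}(x-\ol z)^{-1}$. The span of the $k_z$ is dense in every $H^s_+$, since the Laplace transform is injective. In particular, a bounded sequence in $L^2_+$ converges weakly if it converges pointwise on $\C_+$.

On the space $\cD=\{f\in L^2_+:\hat f\in H^1(0,\infty)\}$ we define
\[
\widehat{Gf}(\xi)=i\partial_\xi\hat f(\xi)\quad(\xi>0),\qquad I(f)=\hat f(0^+).
\]
The closed operator $G$ replaces multiplication by $x$ on $L^2_+$. The space of real polynomials of degree at most $n$ is called $\cP_n$.

We will use the classical product law $\norm{fg}_{H^c}\lesssim\norm f_{H^a}\norm g_{H^b}$, which holds if $a+b>0$, $c\le\min(a,b)$ and $c<a+b-\frac12$, see~\cite[Theorem~8.3.1]{Hormander}. After rescaling it gives, for $s>-\frac12$,
\begin{equation}\label{eq:product}
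\norm{uf}_{\sigma,\kappa}\le C_s\kappa^{-s-\frac12}\norm u_{s,\kappa}\norm f_{\sigma+1,\kappa},\qquad -\tfrac12\le\sigma\le s .
\end{equation}
By interpolation the constant is independent of $\sigma$.

\subsection{Organisation of the paper}

Section~\ref{sec:hierarchy} introduces the hierarchy and the two gauge-transformations. In Section~\ref{sec:results} we review the literature, state our theorems and discuss them. Section~\ref{sec:known} collects the tools that we borrow. The well-posedness theorems are proved in Section~\ref{sec:wp} and the ill-posedness theorem in Section~\ref{sec:ip}. Appendix~\ref{sec:appendix} lists the first equations.

\section{Description of the BO hierarchy}\label{sec:hierarchy}

\subsection{Deriving BO hierarchy equations}

The Lax operator of the BO equation is $L_u=D-T_u$, acting on $L^2_+$. Let $s>-\frac12$ and $u\in H^s_\R$. We call $\kappa\ge1$ \emph{admissible} for $u$ (in $H^s$) if
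\begin{equation}\label{eq:admissible}
C_s\kappa^{-s-\frac12}\norm u_{s,\kappa}\le\tfrac14 .
\end{equation}
The left-hand side is nonincreasing in $\kappa$ and at most $C_s\kappa^{-\frac12-\min(s,0)}\norm u_{H^s}$. So all large $\kappa$ are admissible, uniformly on bounded subsets of $H^s_\R$. The next lemma is standard, compare~\cite{KLV}.

\begin{lemma}\label{lem:lax}
Let $s>-\frac12$ and let $\kappa$ be admissible for $u\in H^s_\R$. Then $L_u$ is self-adjoint with form domain $H^{1/2}_+$, and $L_u+\kappa\ge\frac34\kappa$. For $-\frac12\le\sigma\le s$ the map $L_u+\kappa:H^{\sigma+1}_+\to H^\sigma_+$ is an isomorphism, and
\begin{equation}\label{eq:iso}
\tfrac34\norm f_{\sigma+1,\kappa}\le\norm{(L_u+\kappa)f}_{\sigma,\kappa}\le\tfrac54\norm f_{\sigma+1,\kappa}.
\end{equation}
For $-\frac12\le\sigma\le s+1$ the Hilbert scale generated by $L_u+\kappa$ coincides with $H^\sigma_+$, and, with constants depending only on $s$,
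\begin{equation}\label{eq:scale}
\norm{(L_u+\kappa)^\sigma f}\sim\norm f_{\sigma,\kappa}.
\end{equation}
\end{lemma}

\begin{proof}
By~\eqref{eq:product} we have $\norm{T_uf}_{\sigma,\kappa}\le\frac14\norm f_{\sigma+1,\kappa}$. This gives~\eqref{eq:iso} and, by a Neumann series, invertibility. For $\sigma=-\frac12$ it says that the form of $L_u+\kappa$ lies between $\frac34(D+\kappa)$ and $\frac54(D+\kappa)$. This form is therefore closed and defines a self-adjoint operator. Interpolation and duality give~\eqref{eq:scale} for $|\sigma|\le\frac12$, and~\eqref{eq:iso} allows us to raise $\sigma$ in steps of one.
\end{proof}

We write $R_u(\kappa)=(L_u+\kappa)^{-1}$. By the resolvent identity and~\eqref{eq:product}, the map $u\mapsto R_u(\kappa)$ is continuous from the set~\eqref{eq:admissible} to the bounded operators on $L^2_+$.

For $u\in H^\infty_\R$ put $w_a=L_u^au_+$. The conserved quantities of the BO equation are $E_n(u)=\ip{L_u^nu_+}{u_+}$, see~\cite{Sun,KLV}. Differentiating each occurrence of $u$ gives
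\begin{equation}\label{eq:gradient}
\nabla E_n(u)=w_n+\ol{w_n}-\sum_{a+b=n-1}w_a\ol{w_b}.
\end{equation}

\begin{definition}
For $n\ge1$ the \emph{$n$th BO hierarchy equation} is
\begin{equation}\label{eq:bon}
\partial_tu=\partial_x\nabla E_n(u).
\end{equation}
\end{definition}

\begin{remark}\label{rem:basic}
\begin{enumerate}
\item The linear part of~\eqref{eq:bon} is $\partial_tu=\partial_x|D|^nu$, and $n=1$ gives~\eqref{eq:bo}.
\item If $u$ is a solution, so is $Nu(N^{n+1}t,Nx)$ for $N>0$. The critical Sobolev index is thus $-\frac12$ for every $n$.
\item By~\eqref{eq:product} the map $u\mapsto w_a$ is continuous from $H^n_\R$ to $H^{n-a}_+$ for $0\le a\le n$. Hence the right-hand side of~\eqref{eq:bon} is continuous from $H^n_\R$ to $H^{-1}$. This gives a meaning to solutions in $C(J,H^n_\R)$ on an interval $J$, and they belong to $C^1(J,H^{-1})$.
\end{enumerate}
\end{remark}

\subsection{The gauge-transformations}\label{sec:gauge}

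We first rewrite~\eqref{eq:bon} in a form adapted to~\eqref{eq:gauge}. The operator
\[
B_n=T_{w_n}+T_{\ol{w_n}}-\sum_{a+b=n-1}T_{w_a}T_{\ol{w_b}}
\]
comes from the Lax pair of the hierarchy~\cite{Sun,GH}. A version of the following identity for the generating function of the $E_n$ is contained in~\cite{KLV}.

\begin{proposition}\label{prop:form}
For $u\in H^\infty_\R$ and $n\ge1$ one has
\[
\Pi\partial_x\nabla E_n(u)=i(L_u^{n+1}+B_n)u_+ .
\]
\end{proposition}

\begin{proof}
We have $Dw_a=w_{a+1}+\Pi(uw_a)$ and $D\ol{w_b}=-\ol{w_{b+1}}-\Pi_-(u\ol{w_b})$. Since $\Pi$ annihilates a product of two functions of negative frequency,
\[
\Pi\big(\Pi(uw_a)\ol{w_b}-w_a\Pi_-(u\ol{w_b})\big)=\Pi\big(w_a\Pi(u\ol{w_b})\big)=T_{w_a}T_{\ol{w_b}}u_+ .
\]
Therefore $\Pi D(w_a\ol{w_b})=\Pi(w_{a+1}\ol{w_b}-w_a\ol{w_{b+1}})+T_{w_a}T_{\ol{w_b}}u_+$. The first term telescopes when summed over $a+b=n-1$, and so
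\[
\Pi D\nabla E_n(u)=w_{n+1}+\Pi\big(uw_n-w_n\ol{u_+}+u_+\ol{w_n}\big)-\sum_{a+b=n-1}T_{w_a}T_{\ol{w_b}}u_+ .
\]
As $u-\ol{u_+}=u_+$, the right-hand side equals $(L_u^{n+1}+B_n)u_+$.
\end{proof}

If all projections in $D-T_u$ and in the Toeplitz operators of $B_n$ are deleted, then $L_u$ becomes $D-u$ and $B_n$ becomes multiplication by $\nabla E_n(u)$. These are exactly the terms that the gauge~\eqref{eq:gauge} produces. Indeed, for a smooth solution of~\eqref{eq:bon} choose $F$ with $\partial_xF=u$ and $\partial_tF=\nabla E_n(u)$. Then Proposition~\ref{prop:form} gives
\begin{equation}\label{eq:gauged}
\begin{gathered}
(\partial_t-iD^{n+1})(e^{-iF}u_+)=ie^{-iF}\mathcal R_n(u),\\
\mathcal R_n(u)=\big(L_u^{n+1}-(D-u)^{n+1}\big)u_++\big(B_n-\nabla E_n(u)\big)u_+ .
\end{gathered}
\end{equation}
The remainder $\mathcal R_n$ has no linear part. Its quadratic part is
\[
\Pi_-\Big(\sum_{a+b=n}D^a(uD^bu_+)-u_+|D|^nu\Big),
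\]
which contains no positive frequencies. Thus one gauge removes the bad quadratic terms from the equation for $u_+$ for every $n$. This is the counterpart of the cancellation of bad cubic terms in~\cite{Adams}.

\begin{remark}\label{rem:motivation}
The following observation parallels our construction, but is not used in the proofs. Without $\mathcal R_n$, equation~\eqref{eq:gauged} would be solved by $u_+(t)=\widetilde Wu_+(0)$, where $\widetilde W=e^{iF(t)}e^{itD^{n+1}}e^{-iF(0)}$. This unitary operator satisfies
\[
\widetilde W^{-1}x\widetilde W=x-(n+1)t(D-u_0)^n,
\]
and the right-hand side involves only the initial data. Its analogue on $L^2_+$ is $G-(n+1)tL_{u_0}^n$, the operator in the explicit formulae of~\cite{Gerard,KLV,GH}. We will \emph{define} the solution by means of an operator $W$ which intertwines it with $G$.
\end{remark}

When $s<0$ the function $u_+$ need not belong to $L^2_+$. We then use the gauge-transformation of~\cite{KLV},
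\begin{equation}\label{eq:m}
m_\kappa(u)=R_u(\kappa)u_+\in H^{s+1}_+,
\end{equation}
which gains one derivative and does not depend on $n$ either.

\subsection{Continuity of the gauge-transformations}

The first lemma is essentially contained in~\cite{KLV}.

\begin{lemma}\label{lem:m}
Let $s>-\frac12$ and let $\kappa$ be admissible for $u,v\in H^s_\R$. Then
\[
\norm{m_\kappa(u)-m_\kappa(v)}_{s+1,\kappa}\sim\norm{u-v}_{s,\kappa}\quad\text{and}\quad\norm{m_\kappa(u)}\le2\kappa^{-\frac12}\norm u_{H^{-1/2}}.
\]
\end{lemma}

\begin{proof}
We have $(L_v+\kappa)(m_\kappa(u)-m_\kappa(v))=(u-v)_++T_{u-v}m_\kappa(u)$. In the norm $\norm\cdot_{s,\kappa}$ the first term on the right has size $2^{-1/2}\norm{u-v}_{s,\kappa}$. By \eqref{eq:product}, \eqref{eq:iso} and~\eqref{eq:admissible} the second has size at most $\frac13\norm{u-v}_{s,\kappa}$. The first claim now follows from~\eqref{eq:iso} with $\sigma=s$. The second follows from~\eqref{eq:iso} with $\sigma=-\frac12$.
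\end{proof}

For the exponential gauge we follow~\cite{Adams} in summing the $L^\infty$ norms of the unit frequency pieces of the gauge factor. It is important below that the bounds involve only a negative Sobolev norm of $u$.

\begin{lemma}\label{lem:exp}
Let $-\frac12<s<0$, $0<\delta<s+\frac12$, $u\in L^2_\R$ and $F(x)=\int_0^xu\dd y$. Then $\norm{ue^{\pm iF}}_{H^s}\lesssim\norm u_{H^s}$. Moreover, there are $a_k\ge0$ such that for all $f\in L^2$
\begin{equation}\label{eq:exp}
\norm{\Box_k(e^{\pm iF}f)}\le\sum_la_{k-l}\norm{\Box_lf},\qquad\sum_k(1+|k|)^\delta a_k\lesssim1+\norm u_{H^s}.
\end{equation}
In particular, multiplication by $e^{\pm iF}$ is bounded on $M_{2,p}$.
\end{lemma}

\begin{proof}
For $-1<s<0$ one has $\int_0^1\xi^{-2}|e^{ih\xi}-1|^2h^{-3-2s}\dd h\sim(1+|\xi|)^{2s}$. So any function $\phi$ with $\phi'\in L^2$ satisfies
\[
\norm{\phi'}_{H^s}^2\sim\int_0^1\norm{\phi(\cdot+h)-\phi}^2h^{-3-2s}\dd h .
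\]
The increments of $\phi=e^{\pm iF}$ are pointwise bounded by those of $F$, which proves the first claim.

Let $(\chi(\cdot-j))_{j\in\Z}$ be a smooth partition of unity with $\chi$ supported in $[-1,1]$, and let $b_j=\norm{\chi(D-j)\phi}_{L^\infty}$. Then $b_j\lesssim1$, and $b_j\lesssim|j|^{-1}\norm{1_{[j-1,j+1]}(D)\phi'}$ for $|j|\ge2$. As $1+s-\delta>\frac12$, the Cauchy--Schwarz inequality gives $\sum_j(1+|j|)^\delta b_j\lesssim1+\norm{\phi'}_{H^s}$. In view of the Fourier supports we may take $a_k=\sum_{|j-k|\le2}b_j$, summed over both signs.
\end{proof}

\section{Statement of results}\label{sec:results}

\subsection{Prior work}

For the BO equation on the line, the gauge~\eqref{eq:gauge} led to global well-posedness in $H^1$~\cite{Tao} and later in $L^2$~\cite{IK}. On the torus G\'erard, Kappeler and Topalov~\cite{GKT} proved well-posedness for $s>-\frac12$ and ill-posedness for $s=-\frac12$. Killip, Laurens and Vi\c{s}an~\cite{KLV} reached $s>-\frac12$ in both geometries by the method of commuting flows. Ill-posedness on the line for $s<-\frac12$ goes back to~\cite{BL}.

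For the third-order equation ($n=2$) on the line, Feng and Han~\cite{FH} treated $s\ge4$. Closely related third-order models were solved for $s\ge2$ in~\cite{LPP} and for $s\ge1$ in~\cite{MP}. The lowest regularity known to us is in Wan's theorem~\cite{Wan}, which gives well-posedness in $L^2(\R)$. For the fourth-order equation ($n=3$), Tanaka~\cite{Tanaka} obtained local well-posedness for $s>\frac72$ and global well-posedness for $s\ge4$. On the torus Gassot~\cite{Gassot} showed that the threshold for $n=2$ is $s=0$, and she expects it to rise by half a derivative with each further equation.

G\'erard~\cite{Gerard} found an explicit formula for the solutions of~\eqref{eq:bo}, and Chen~\cite{Chen} extended it to $L^2$ data. Its relation to the unitary flow of the Lax pair is worked out in~\cite{BKV}. A formula for a dense class of commuting Hamiltonians is given in~\cite{KLV}. The work closest to ours is that of G\'erard and He~\cite{GH}. They prove the explicit formula for any given solution of~\eqref{eq:bon} in $C(\R,H^s_\R)$ with $s>n+\frac12$, and apply it to travelling waves and zero-dispersion limits. They do not develop a Cauchy theory, and they leave the extension of the formula to $L^2$ data open~\cite[Remark~3]{GH}.

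Explicit formulae have been used to prove well-posedness for the cubic Szeg\H{o} equation~\cite{GP}, the continuum Calogero--Moser models~\cite{KLV2} and the half-wave maps equation~\cite{GL}. Among the results for other hierarchies we mention~\cite{AdamsNLS,Adams} for NLS and dNLS, and the theorem of Klaus, Koch and Liu~\cite{KKL} that the KdV hierarchy is well-posed in $H^{-1}(\R)$.

\subsection{Main results}

We consider the Cauchy problem
\begin{equation}\label{eq:cauchy}
\begin{cases}
\partial_tu=\partial_x\nabla E_n(u)\\
u(t=0)=u_0
\end{cases}
\end{equation}
on the real line.

\begin{theorem}\label{thm:sobolev}
Let $n\ge1$ and $s>-\frac12$. Then~\eqref{eq:cauchy} is globally well-posed in $H^s_\R$, in the following sense.
\begin{enumerate}
\item Every $u_0\in H^\infty_\R$ has a unique solution $S_n(\cdot)u_0\in C(\R,H^\infty_\R)$.
\item The map $S_n$ extends uniquely to a continuous map $\R\times H^s_\R\to H^s_\R$.
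\item If $\norm{u_0}_{H^s}\le r$, then $\sup_{t\in\R}\norm{S_n(t)u_0}_{H^s}\le C(s,r)\norm{u_0}_{H^s}$, with a constant independent of $n$.
\item If $s\ge n$, then $S_n(\cdot)u_0$ solves~\eqref{eq:cauchy}. It is the only solution in $C(J,H^n_\R)$ on any interval $J\ni0$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:modulation}
Let $n\ge1$ and $2\le p<\infty$. Parts (2) and (3) of Theorem~\ref{thm:sobolev} remain true if $H^s_\R$ is replaced by the real-valued elements of $M_{2,p}$.
\end{theorem}

Theorem~\ref{thm:modulation} seems to be new even for $n=1$. Both theorems are derived from the next one, which treats all linear combinations of the flows together and describes them in the gauged variable~\eqref{eq:m}. For $u\in H^s_\R$ and a real polynomial $\psi$, let
\[
A_{u,\psi}=\text{the closure of }G-\psi(L_u)\text{ defined on }\cD\cap\Dom\psi(L_u).
\]

\begin{theorem}\label{thm:general}
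Let $s>-\frac12$. For $u\in H^s_\R$ and every real polynomial $\psi$ the operator $A_{u,\psi}$ is well defined, has no spectrum in $\C_+$, and $I$ extends continuously to its domain. There are maps $\Phi_\psi:H^s_\R\to H^s_\R$ with the following properties.
\begin{enumerate}
\item $(\psi,u)\mapsto\Phi_\psi(u)$ is continuous on $\cP_n\times H^s_\R$ for every $n$.
\item $\Phi_0=\mathrm{id}$ and $\Phi_\chi\circ\Phi_\psi=\Phi_{\psi+\chi}$.
\item If $\norm u_{H^s}\le r$, then $\norm{\Phi_\psi(u)}_{H^s}\le C(s,r)\norm u_{H^s}$. For $\kappa\ge\kappa(s,r)$, the function $v=\Phi_\psi(u)$ is the only element of $H^s_\R$ which obeys this bound and satisfies
\begin{equation}\label{eq:explicit}
m_\kappa(v)(z)=\frac1{2\pi i}I\big((A_{u,\psi}-z)^{-1}m_\kappa(u)\big),\qquad z\in\C_+ .
\end{equation}
If $s\ge0$, the same formula holds with $u_+,v_+$ in place of $m_\kappa(u),m_\kappa(v)$.
\end{enumerate}
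\end{theorem}

We will show that $S_n(t)=\Phi_{t\psi_n}$, where $\psi_n(E)=(n+1)E^n$. In particular the flows commute on $H^s_\R$. Our last theorem says that the range of $s$ cannot be enlarged.

\begin{theorem}\label{thm:ill}
Let $n\ge1$, $t\ne0$ and $s\le-\frac12$. Then $S_n(t)$ has no continuous extension from $H^\infty_\R$ to a map $H^s_\R\to H^s_\R$. Moreover, there are real Schwartz functions $u_j$ with
\[
\norm{u_j}_{H^{-1/2}}\to0\qquad\text{and}\qquad\norm{S_n(t)u_j}_{H^{-1/2}}\to\infty .
\]
\end{theorem}

\subsection{Discussion}

By Theorems~\ref{thm:sobolev} and~\ref{thm:ill} the threshold on the line is $-\frac12$ for the whole hierarchy. This lowers the known regularity by half a derivative for $n=2$ and by four derivatives for $n=3$. Comparison with~\cite{Gassot} shows that already for $n=2$ the line and the torus have different thresholds, unlike for the BO equation.

At low regularity we use the same notion of solution as~\cite{KLV,GKT,Gassot}, namely the limit of smooth solutions. Formula~\eqref{eq:explicit} characterises this limit without reference to an approximation. We make no claim of unconditional uniqueness below $H^n$.

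Our argument needs integrability throughout. Unlike the Fourier restriction norm method of~\cite{Adams}, it does not tolerate a change of the coefficients. In return, the order of the equation enters the construction only as the power of a resolvent used for regularisation. Two points carry the proof. First, $A_{u,\psi}$ remains maximal dissipative for rough $u$ and depends continuously on it. Second, no mass is lost in weak limits, which is also the concern of the stability principle in~\cite{GL}. Here this follows from a bound on high frequencies alone, through identity~\eqref{eq:balance} below. No local smoothing estimate is required.

\section{Known estimates and identities}\label{sec:known}

\subsection{Dissipative operators}

We use two classical theorems on a Hilbert space, see~\cite[Sections~II.3 and~III.4]{EN}.

\begin{proposition}[Lumer--Phillips]\label{prop:LP}
Let $A^0$ be densely defined with $\im\ip{A^0f}f\le0$. Then $A^0$ is closable. If $A^0-i$ has dense range, its closure $A$ satisfies $\norm{(A-z)^{-1}}\le(\im z)^{-1}$ for all $z\in\C_+$, and $-iA$ generates a strongly continuous contraction semigroup $(e^{-i\xi A})_{\xi\ge0}$.
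\end{proposition}

Such an operator $A$ is called \emph{maximal dissipative}.

\begin{proposition}[Trotter--Kato]\label{prop:TK}
If $A_j$ and $A$ are maximal dissipative and $(A_j-i)^{-1}\to(A-i)^{-1}$ strongly, then $e^{-i\xi A_j}\to e^{-i\xi A}$ strongly for every $\xi\ge0$.
\end{proposition}

The basic example is $G$, for which $e^{-i\xi G}$ is the left shift by $\xi$ on the Fourier side. One has
\begin{gather}
\ip{Gf}g-\ip f{Gg}=-\tfrac i{2\pi}I(f)\ol{I(g)},\qquad f,g\in\cD,\label{eq:green}\\
\big((G-z)^{-1}f\big)(x)=\frac{f(x)-f(z)}{x-z},\qquad f(z)=\frac1{2\pi i}I\big((G-z)^{-1}f\big),\label{eq:Gres}
\end{gather}
where $f\in L^2_+$ and $z\in\C_+$ in the second line, see~\cite{Gerard}. In particular $(G-z)^{-1}$ is bounded on $H^k_+$ for every integer $k\ge0$.

\subsection{Commutator identities}

For $b\in H^\infty$ the operator $T_b$ preserves $\cD$, and
\begin{equation}\label{eq:GT}
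[G,T_b]f=\tfrac i{2\pi}I(f)\Pi b,\qquad I(T_bf)=\int bf\dd x,
\end{equation}
see~\cite{Sun,Gerard}. This follows by differentiating $\frac1{2\pi}\int_0^\infty\hat b(\xi-\eta)\hat f(\eta)\dd\eta$ in $\xi$ and integrating by parts. If $g$ and $Dg$ lie in $\cD$, then $Gg\in H^1_+$, $[G,D]g=ig$ and $I(Dg)=0$. For such $g$ and $u\in H^\infty_\R$ we therefore have
\begin{equation}\label{eq:GL}
[G,L_u]g=ig-\tfrac i{2\pi}I(g)u_+,\qquad I(L_ug)=-\ip g{u_+}.
\end{equation}
These identities may be iterated on
\[
\cD^\infty=\{g\in\cD\cap H^\infty:Gg\in H^\infty\},
\]
which is invariant under $D$ and $T_b$. For rough $u$ we need their resolvent form. There $u_+$ is replaced by the gauged variable.

\begin{lemma}\label{lem:GR}
Let $s>-\frac12$, let $\kappa$ be admissible for $u\in H^s_\R$, and put $R=R_u(\kappa)$ and $m=m_\kappa(u)$. For $f\in\cD$ one has $Rf\in\cD$ and
\begin{equation}\label{eq:GR}
GRf=RGf-iR^2f+\tfrac i{2\pi}I(Rf)m,\qquad\kappa I(Rf)=I(f)+\ip fm .
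\end{equation}
\end{lemma}

\begin{proof}
Put $\alpha=\kappa^{-1}(I(f)+\ip fm)$. The claim is that the triple
\[
\big(Rf,\ RGf-iR^2f+\tfrac i{2\pi}\alpha m,\ \alpha\big)
\]
belongs to the closed subspace $\Gamma=\{(g,Gg,I(g)):g\in\cD\}$ of $L^2_+\times L^2_+\times\C$.

First let $u\in H^\infty_\R$. In the graph norm of $\cD$ the operator $T_u$ is bounded and $(D+\kappa)^{-1}$ has norm $O(\kappa^{-1})$. For very large $\kappa$ a Neumann series thus shows that $g=Rf$ and $Dg$ belong to $\cD$, and~\eqref{eq:GL} gives the claim. The triple is real-analytic in $\kappa$, so it lies in $\Gamma$ for all admissible $\kappa$.

The triple also depends continuously on $u\in H^s_\R$. The general case follows by approximating $u$ with $1_{[-j,j]}(D)u$.
\end{proof}

\section{Estimates leading to well-posedness}\label{sec:wp}

We first construct the operator $W$ announced in Remark~\ref{rem:motivation}, and use it to define flows on $L^2_\R$ and then on $H^s_\R$. Only afterwards do we show that these flows solve~\eqref{eq:bon}. In particular, the existence of smooth solutions is not assumed.

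\subsection{The propagator}

In this subsection $s>-\frac12$, $u\in H^s_\R$ and $\psi\in\cP_n$ with $n\ge1$. We abbreviate $L=L_u$ and $A=A_{u,\psi}$, and write $A^0$ for $G-\psi(L)$ on $\cD\cap\Dom\psi(L)$. By Lemma~\ref{lem:GR} and the resolvent identity, the space
\[
\mathcal C_u=R_u(\kappa)^n\cD
\]
does not depend on the admissible $\kappa$. It is dense in $L^2_+$ and contained in $\Dom A^0$.

\begin{proposition}\label{prop:max}
The operator $A$ is maximal dissipative, and $(A-z)\mathcal C_u$ is dense in $L^2_+$ for each $z\in\C_+$. The functional $I$ extends continuously from $\Dom A^0$ to $\Dom A$, where
\begin{equation}\label{eq:greenA}
\ip{Af}g-\ip f{Ag}=-\tfrac i{2\pi}I(f)\ol{I(g)}.
\end{equation}
\end{proposition}

\begin{proof}
On $\Dom A^0$ the identity~\eqref{eq:greenA} follows from~\eqref{eq:green}. In particular $\im\ip{A^0f}f=-\frac1{4\pi}|I(f)|^2$. So $A^0$ is closable, $I$ is continuous in its graph norm, and~\eqref{eq:greenA} extends to $\Dom A$. By Proposition~\ref{prop:LP} it remains to prove the density.

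For large $\lambda$ put $Q=\lambda R_u(\lambda)$. Then $\norm Q\le2$, and $Q\to1$ strongly as $\lambda\to\infty$. By~\eqref{eq:GR}, for $f\in\cD$,
\begin{gather*}
|I(Qf)|\le|I(f)|+\norm{m_\lambda(u)}\norm f,\\
\norm{[G,Q]f}\le4\lambda^{-1}\norm f+\norm{m_\lambda(u)}\,|I(Qf)| .
\end{gather*}
Since $\norm{m_\lambda(u)}\to0$ by Lemma~\ref{lem:m}, there are $\eps_\lambda\to0$ with
\begin{equation}\label{eq:friedrichs}
\norm{[G,Q^n]f}\le\eps_\lambda\big(\norm f+|I(f)|\big),\qquad f\in\cD .
\end{equation}

Suppose that $h\perp(A-z)\mathcal C_u$, and let $g=Q^nh$. For $f\in\cD$ the relation $\ip{(A-z)Q^nf}h=0$ reads
\begin{equation}\label{eq:weak}
\ip{Gf}g=\ip f{(\psi(L)+\ol z)g}-\ip{[G,Q^n]f}h .
\end{equation}
If $\hat f\in C_c^\infty(0,\infty)$, then $I(f)=0$ and the right-hand side is $O(\norm f)$. Hence $\hat g\in H^1(0,\infty)$, that is, $g\in\cD$. We may therefore take $f=g$ in~\eqref{eq:weak}. The imaginary part gives
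\[
\im z\,\norm g^2+\tfrac1{4\pi}|I(g)|^2\le\eps_\lambda\big(\norm g+|I(g)|\big)\norm h .
\]
Thus $\norm{Q^nh}\lesssim_z\eps_\lambda\norm h$. Letting $\lambda\to\infty$ we find $h=0$.
\end{proof}

Let $V(\xi)=e^{-i\xi A}$. For $f\in\Dom A$ we define $Wf=W_{u,\psi}f$ by
\[
\widehat{Wf}(\xi)=I(V(\xi)f)\quad\text{for }\xi\ge0,\qquad\widehat{Wf}(\xi)=0\quad\text{for }\xi<0 .
\]
By~\eqref{eq:greenA} we have $\partial_\xi\norm{V(\xi)f}^2=-\frac1{2\pi}|\widehat{Wf}(\xi)|^2$, and hence
\begin{equation}\label{eq:balance}
\norm{1_{[0,\xi]}(D)Wf}^2=\norm f^2-\norm{V(\xi)f}^2 .
\end{equation}
So $W$ extends to a contraction on $L^2_+$, for which~\eqref{eq:balance} persists. It is an isometry if and only if $V(\xi)\to0$ strongly as $\xi\to\infty$. This construction is the translation representation of Lax and Phillips~\cite{LaxPhillips}. Note that $W_{u,0}=1$.

The definition gives $WV(\xi)=e^{-i\xi G}W$. Consequently,
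\begin{equation}\label{eq:intertwine}
Wg\in\cD,\qquad GWg=WAg,\qquad I(Wg)=I(g)\qquad\text{for }g\in\Dom A .
\end{equation}
Combining this with~\eqref{eq:Gres} we obtain
\begin{equation}\label{eq:key}
\big(W(A-z)g\big)(z)=\frac1{2\pi i}I(g),\qquad g\in\Dom A,\ z\in\C_+ .
\end{equation}
Whenever we compare different operators $A$, we will apply~\eqref{eq:key} only to $g\in\Dom A^0$, where $I$ has its original meaning.

\begin{proposition}\label{prop:conv}
Let $u_j\to u$ in $H^s_\R$ and $\psi_j\to\psi$ in $\cP_n$. Denote the corresponding operators by $A_j$, $V_j$ and $W_j$. Then $V_j(\xi)\to V(\xi)$ strongly for each $\xi\ge0$, and $W_j\to W$ weakly. If $W$ is an isometry, then $W_j\to W$ strongly.
\end{proposition}

\begin{proof}
Fix $\kappa$ admissible for $u$ and all $u_j$, and write $R_j$ and $R$ for the resolvents. Then $R_j\to R$ in norm and $m_\kappa(u_j)\to m_\kappa(u)$ in $L^2$. Let $f\in\cD$. Applying~\eqref{eq:GR} $n$ times, we see that $g_j=R_j^nf$ converges to $g=R^nf$ in the graph norm of $G$. Moreover $\psi_j(L_{u_j})R_j^n$ is a polynomial in $R_j$ with convergent coefficients. For $z\in\C_+$ it follows that
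\[
h_j:=(A_j-z)g_j\to(A-z)g=:h .
\]
By the uniform resolvent bound and~\eqref{eq:key},
\begin{gather*}
(A_j-z)^{-1}h=g_j+o(1)\to(A-z)^{-1}h,\\
(W_jh)(z)=\tfrac1{2\pi i}I(g_j)+o(1)\to(Wh)(z).
\end{gather*}
Such $h$ are dense by Proposition~\ref{prop:max}, so both limits hold for all $h\in L^2_+$. The first gives $V_j(\xi)\to V(\xi)$ by Proposition~\ref{prop:TK}, and the second gives $W_jh\rightharpoonup Wh$. If $W$ is an isometry, then $\norm{W_jh}\le\norm{Wh}$ and the convergence is strong.
\end{proof}

\subsection{Square-integrable data}

For $u\in L^2_\R$ we define
\begin{equation}\label{eq:Phi}
\Phi_\psi(u)=2\re\big(W_{u,\psi}u_+\big).
\end{equation}

\begin{proposition}\label{prop:L2}
Let $u\in L^2_\R$, let $\psi,\chi$ be real polynomials and put $v=\Phi_\psi(u)$. Then $W=W_{u,\psi}$ is unitary, and
\begin{equation}\label{eq:group}
WL_uW^{-1}=L_v,\qquad W_{v,\chi}W_{u,\psi}=W_{u,\psi+\chi}.
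\end{equation}
In particular $\Phi_\chi\circ\Phi_\psi=\Phi_{\psi+\chi}$ on $L^2_\R$.
\end{proposition}

\begin{proof}
Here $\Dom L=H^1_+$. Fix an admissible $\kappa$ and let $\lambda\ge\max(\kappa,\norm u^2)$. With $Q=\lambda R_u(\lambda)$ consider the bounded self-adjoint operator
\[
L^{(\lambda)}=\lambda(1-Q)=LQ\ge-\kappa .
\]
Since $\psi(L)$ commutes with $Q$, the identities~\eqref{eq:GR} hold with $A$ in place of $G$, first on $\Dom A^0$ and then by closure on $\Dom A$. So $Q$ preserves $\Dom A$, and for $g\in\Dom A$
\begin{equation}\label{eq:AL}
\begin{gathered}
{}[A,L^{(\lambda)}]g=iQ^2g-\tfrac i{2\pi}I(Qg)Qu_+,\\
I(L^{(\lambda)}g)=-\ip{Qg}{u_+},\qquad I(Qg)=I(g)+\lambda^{-1}\ip{Qg}{u_+}.
\end{gathered}
\end{equation}

\emph{Step 1: $W$ is an isometry.} Let $f\in\Dom A$, $g=V(\xi)f$ and $\alpha=\ip{Qg}{u_+}$. By~\eqref{eq:greenA} and~\eqref{eq:AL},
\begin{align*}
\partial_\xi\ip{L^{(\lambda)}g}g&=i\ip{[A,L^{(\lambda)}]g}g-\tfrac1{2\pi}I(L^{(\lambda)}g)\ol{I(g)}\\
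&=-\norm{Qg}^2+\tfrac1\pi\re\big(\ol\alpha I(g)\big)+\tfrac1{2\pi\lambda}|\alpha|^2\\
&\le-\tfrac12\norm{Qg}^2+\norm u^2|I(g)|^2 .
\end{align*}
We integrate, using $\int_0^\infty|I(V(\xi)f)|^2\dd\xi\le2\pi\norm f^2$, and get
\[
\frac12\int_0^\infty\norm{QV(\xi)f}^2\dd\xi\le\ip{L^{(\lambda)}f}f+(\kappa+2\pi\norm u^2)\norm f^2 .
\]
By density and Fatou's lemma this holds for all $f\in L^2_+$. For $f\in H^1_+$ the right-hand side stays bounded as $\lambda\to\infty$, so $\int_0^\infty\norm{V(\xi)f}^2\dd\xi<\infty$. The integrand is nonincreasing and hence tends to zero. By density $V(\xi)\to0$ strongly.

\emph{Step 2: $WL_u\subset L_vW$.} Let $f\in H^1_+$, $h=Wf$, $z\in\C_+$ and $g=(A-z)^{-1}f$. Then
\[
(A-z)L^{(\lambda)}g=L^{(\lambda)}f+iQ^2g-\tfrac i{2\pi}I(Qg)Qu_+ .
\]
Apply $W$, evaluate at $z$ and let $\lambda\to\infty$. By~\eqref{eq:key} and~\eqref{eq:AL}, and since $I(g)=2\pi ih(z)$ and $Wu_+=v_+$, this gives
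\[
-\tfrac1{2\pi i}\ip g{u_+}=(WLf)(z)+i(Wg)(z)+h(z)v_+(z).
\]
By~\eqref{eq:intertwine} and~\eqref{eq:Gres} we have $(Wg)(x)=\frac{h(x)-h(z)}{x-z}$. Thus $(Wg)(z)=h'(z)$. By Step~1 and $\int\ol{v_+}(x-z)^{-1}\dd x=0$ we also have
\[
\ip g{u_+}=\ip{Wg}{v_+}=\int\frac{h\,\ol{v_+}}{x-z}\dd x .
\]
Using Cauchy's formula for $hv_+$ we conclude that
\[
\ip{WLf}{k_z}=-ih'(z)-\frac1{2\pi i}\int\frac{vh}{x-z}\dd x=\ip h{L_vk_z}.
\]
The $k_z$ span a dense subspace of $H^1_+$, which is a core for $L_v$. So $h\in\Dom L_v$ and $L_vh=WLf$.

\emph{Step 3: the group law.} Choose $n$ with $\psi,\chi\in\cP_n$ and let $g\in\mathcal C_u$. By~\eqref{eq:intertwine} and Step~2 we have $Wg\in\cD\cap\Dom L_v^n$, $I(Wg)=I(g)$ and $A_{v,\chi}Wg=WA_{u,\psi+\chi}g$. For $f=(A_{u,\psi+\chi}-z)g$, two applications of~\eqref{eq:key} give
\[
(W_{v,\chi}Wf)(z)=\tfrac1{2\pi i}I(g)=(W_{u,\psi+\chi}f)(z).
\]
For each $z$ such $f$ are dense, which proves the second identity in~\eqref{eq:group}. Taking $\chi=-\psi$ shows that the isometry $W_{v,-\psi}$ is onto and that $W$ is its inverse. So $W$ is unitary, and the inclusion of Step~2 is an equality.
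\end{proof}

\subsection{Estimates in Sobolev spaces}

\begin{lemma}\label{lem:apriori}
Let $s>-\frac12$ and $r>0$. There is $C=C(s,r)$ such that for all $u\in L^2_\R\cap H^s$ with $\norm u_{H^s}\le r$ and all real polynomials $\psi$,
\begin{equation}\label{eq:apriori}
\norm{W_{u,\psi}^{\pm1}f}_{H^\sigma}\le C\norm f_{H^\sigma},\qquad-\tfrac12\le\sigma\le s+1,\quad f\in L^2_+\cap H^\sigma .
\end{equation}
\end{lemma}

\begin{proof}
Put $v=\Phi_\psi(u)$. If $v\in H^s$ and $\kappa$ is admissible for both $u$ and $v$, then \eqref{eq:scale} and~\eqref{eq:group} give
\begin{equation}\label{eq:conditional}
\norm{W^{\pm1}f}_{\sigma,\kappa}\le C_s'\norm f_{\sigma,\kappa}
\end{equation}
in the stated range, for some $C_s'\ge1$. So it suffices to find such a $\kappa$ depending only on $s$ and $r$.

Let $s\le0$. Choose $\kappa$ so that the left-hand side of~\eqref{eq:admissible} is at most $(8C_s')^{-1}$ on the ball of radius $r$. By Propositions~\ref{prop:conv} and~\ref{prop:L2} the path $v(\tau)=\Phi_{\tau\psi}(u)$ is continuous in $L^2$, hence in $H^s$. As long as $\kappa$ is admissible for $v(\tau)$, estimate~\eqref{eq:conditional} with $f=u_+$ shows that $v(\tau)$ satisfies~\eqref{eq:admissible} with $\frac18$ in place of $\frac14$. By continuity $\kappa$ is admissible for all $\tau$.

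For $s>0$ we may assume inductively that the lemma holds for $\max(s-1,0)$. Applied with $\sigma=s$ and $f=u_+$, it bounds $\norm v_{H^s}$ in terms of $s$ and $r$. This provides the required $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
The statements about $A_{u,\psi}$ are contained in Proposition~\ref{prop:max}. Let $\norm u_{H^s}\le r$ and $u_j=1_{[-j,j]}(D)u$. By~\eqref{eq:balance}, Proposition~\ref{prop:L2} and~\eqref{eq:apriori}, for $f\in H^{1/2}_+$,
\[
\norm{V_j(\xi)f}=\norm{1_{(\xi,\infty)}(D)W_jf}\le C\xi^{-\frac12}\norm f_{H^{1/2}} .
\]
By Proposition~\ref{prop:conv} the same bound holds for $V(\xi)f$. Hence \emph{$W_{u,\psi}$ is an isometry for every $u\in H^s_\R$}, and the convergence $W_j\to W$ in Proposition~\ref{prop:conv} is always strong. The bound~\eqref{eq:apriori} for $W_j$ passes to $W$. Thus $W$ acts boundedly on $H^s_+$, by continuous extension if $s<0$, and~\eqref{eq:Phi} defines $\Phi_\psi$ on $H^s_\R$ with the bound claimed in~(3).

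Now let $u_j\to u$ in $H^s_\R$ and $\psi_j\to\psi$ in $\cP_n$ be arbitrary. For $f\in H^\infty_+$ the sequence $W_jf$ converges to $Wf$ in $L^2$ and is bounded in $H^{s+1}$. So it converges in $H^s$. Moreover,
\[
\norm{W_j\Pi u_j-W\Pi u}_{H^s}\le C\norm{\Pi u_j-f}_{H^s}+\norm{W_jf-Wf}_{H^s}+C\norm{f-\Pi u}_{H^s}.
\]
Letting $j\to\infty$ and then $f\to\Pi u$ proves~(1). Part~(2) follows from Proposition~\ref{prop:L2} by density.

Finally, let $\kappa$ be admissible for all functions of norm at most $Cr$, where $C\ge1$. For $u\in L^2_\R\cap H^s$, \eqref{eq:group} gives $m_\kappa(\Phi_\psi(u))=Wm_\kappa(u)$. This extends to all $u\in H^s_\R$ with $\norm u_{H^s}\le r$ by~(1), Lemma~\ref{lem:m} and the strong convergence of $W_j$. By~\eqref{eq:key} it is the same as~\eqref{eq:explicit}, and by Lemma~\ref{lem:m} it determines $v$. For $s\ge0$ the last assertion is~\eqref{eq:Phi} combined with~\eqref{eq:key}.
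\end{proof}

\subsection{The equation and uniqueness}

From now on $\psi_n(E)=(n+1)E^n$, and we set $S_n(t)=\Phi_{t\psi_n}$.

\begin{proposition}\label{prop:solves}
For $u_0\in H^n_\R$ the function $t\mapsto S_n(t)u_0$ solves~\eqref{eq:cauchy}.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:general} and Remark~\ref{rem:basic}(3) we can pass to the limit in the integrated equation. So we may assume that $u_0\in H^\infty_\R$, in which case the orbit lies in $C(\R,H^\infty_\R)$. By the group law and Proposition~\ref{prop:form} it suffices to show, for $u\in H^\infty_\R$ and $z\in\C_+$, that
\begin{equation}\label{eq:generator}
\partial_t\big|_{t=0}(W_tu_+)(z)=(Pu_+)(z),\qquad W_t=W_{u,t\psi_n},\quad P=i(L^{n+1}+B_n).
\end{equation}

Let $g=(G-z)^{-1}u_+$, which lies in $\cD^\infty$ by~\eqref{eq:Gres}. We have $(A_{u,t\psi_n}-z)g=u_+-t\psi_n(L)g$ and $I(g)=2\pi iu_+(z)$. Hence~\eqref{eq:key} gives
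\[
(W_tu_+)(z)-u_+(z)=t\,\big(W_t\psi_n(L)g\big)(z).
\]
Since $W_t\to1$ strongly as $t\to0$, the derivative in~\eqref{eq:generator} exists and equals $(\psi_n(L)g)(z)$.

On the other hand, \eqref{eq:GT} and~\eqref{eq:GL} give for $f\in\cD^\infty$
\begin{align*}
[G,B_n]f&=\tfrac i{2\pi}\Big(I(f)w_n-\sum_{a+b=n-1}\ip f{w_b}w_a\Big),\\
[G,L^{n+1}]f&=i(n+1)L^nf-\tfrac i{2\pi}\Big(I(f)w_n-\sum_{a+b=n-1}\ip f{w_b}w_a\Big),
\end{align*}
as well as $I(B_nf)=\ip f{w_n}=-I(L^{n+1}f)$. Thus $[G,P]=-\psi_n(L)$ and $I\circ P=0$ on $\cD^\infty$. It follows that $Pu_+-\psi_n(L)g=(G-z)Pg$. By~\eqref{eq:Gres} the value of this function at $z$ is $\frac1{2\pi i}I(Pg)=0$, which proves~\eqref{eq:generator}.
\end{proof}

Uniqueness will follow from a weak Lipschitz bound.

\begin{lemma}\label{lem:lipschitz}
Let $z\in\C_+$ and $r,T>0$. For $|t|\le T$ and $u,v\in H^n_\R$ of norm at most $r$,
\[
\big|(\Pi S_n(t)u)(z)-(\Pi S_n(t)v)(z)\big|\lesssim_{n,z,r,T}\norm{u-v}_{H^{-1}}.
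\]
\end{lemma}

\begin{proof}
Write $A_u,A_v,W_u,W_v$ for the operators belonging to $t\psi_n$. By Lemma~\ref{lem:apriori} the functions
\[
g=(A_u-z)^{-1}u_+=W_u^{-1}(G-z)^{-1}W_uu_+\qquad\text{and}\qquad h=W_v^{-1}k_z
\]
are bounded in $H^n_+$. By Lemma~\ref{lem:lax} this space is the domain of $L^n$ for every potential in $H^n_\R$. Now $(G-z)^{-1}W_uu_+\in\cD\cap H^n_+$ and $W_u^{-1}=W_{S_n(t)u,-t\psi_n}$, so~\eqref{eq:intertwine} shows that $g\in\cD$.

We may therefore apply~\eqref{eq:key} to $g$ with both $A_u$ and $A_v$. Since $(A_v-z)g=u_++(n+1)t(L_u^n-L_v^n)g$, this yields
\[
(W_uu_+)(z)-(W_vv_+)(z)=\ip{u_+-v_++(n+1)t(L_u^n-L_v^n)g}h .
\]
Finally,
\[
\ip{(L_u^n-L_v^n)g}h=-\sum_{a+b=n-1}\int(u-v)\,L_u^ag\,\ol{L_v^bh}\dd x,
\]
and $h$, $L_u^ag$ and $L_v^bh$ are bounded in the algebra $H^1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sobolev}]
After Theorem~\ref{thm:general} and Proposition~\ref{prop:solves}, only uniqueness remains. Let $u\in C(J,H^n_\R)$ solve~\eqref{eq:cauchy}, fix $z\in\C_+$ and put $\theta(t)=(\Pi S_n(-t)u(t))(z)$. For $t_0\in J$ the function $\tilde u(t)=S_n(t-t_0)u(t_0)$ solves the same equation and agrees with $u$ at $t_0$. By Remark~\ref{rem:basic}(3), $\norm{u(t)-\tilde u(t)}_{H^{-1}}=o(|t-t_0|)$. The group law gives $\theta(t_0)=(\Pi S_n(-t)\tilde u(t))(z)$. So Lemma~\ref{lem:lipschitz} shows that $\theta'(t_0)=0$. Thus $\theta$ is constant for every $z$, which means that $u(t)=S_n(t)u_0$.
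\end{proof}

\subsection{Estimates in modulation spaces}

Fix $2\le p<\infty$ and choose $s$ and $\delta$ with
\[
\tfrac1{2p}<\delta<s+\tfrac12<\tfrac1p .
\]
Then $-\frac12<s<0$ and $M_{2,p}\subset H^s$. We will express the modulation norm through $L_u$. The gauge~\eqref{eq:gauge} diagonalises $D-u$ exactly, and the next lemma shows that at high energy the projection in $L_u$ causes only a small error. Implicit constants in this subsection depend on $p$, $s$, $\delta$ and $r$.

\begin{lemma}\label{lem:compare}
Let $u\in L^2_\R$ with $\norm u_{H^s}\le r$, and let $F$ be as in Lemma~\ref{lem:exp}. For $z=k+i$ with $k\ge K_0(r)$ and $g\in L^2_+$,
\[
\norm{(L_u-z)^{-1}g-e^{iF}(D-z)^{-1}e^{-iF}g}\lesssim k^{-2\delta}\norm g_{M_{2,p}}.
\]
\end{lemma}

\begin{proof}
Let $\widetilde R=e^{iF}(D-z)^{-1}e^{-iF}=(D-u-z)^{-1}$, acting on $L^2(\R)$, and let
\[
Y=(|D|+k)^{-\frac12}\,ue^{iF}\,|D-z|^{-\frac12}.
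\]
For $\zeta\in\R$ put $N=|\zeta|+k$. Substituting $\xi=k+\tau$ and splitting the integral at $|\tau|=N/2$ and $|\tau|=2N$, we find
\begin{align*}
\int\frac{\dd\xi}{(|\xi+\zeta|+k)|\xi-z|}&\lesssim\int\frac{\dd\tau}{(|\tau+\zeta|+k)(1+|\tau|)}\\
&\lesssim\frac{\log(2+N)}N\lesssim k^{-2\delta}(1+|\zeta|)^{2s}.
\end{align*}
So the Hilbert--Schmidt norm of $Y$ is $\lesssim k^{-\delta}\norm{ue^{iF}}_{H^s}\lesssim k^{-\delta}$, by Lemma~\ref{lem:exp}.

Write $[\phi]=\norm{|D-z|^{-1/2}e^{-iF}\phi}$. For $\phi\in L^2$ and $y\in H^1$ we obtain
\begin{equation}\label{eq:four}
\begin{aligned}
\norm{\widetilde R\phi}&\le[\phi],&\qquad\norm{u\widetilde R\phi}_{-\frac12,k}&\lesssim k^{-\delta}[\phi],\\
[uy]&\lesssim k^{-\delta}\norm y_{\frac12,k},&\norm{uy}_{-\frac12,k}&\lesssim k^{-\delta}\norm y_{\frac12,k}.
\end{aligned}
\end{equation}
These follow from $|D-z|\ge1$, the bound on $Y$, the bound on $Y^*$, and~\eqref{eq:product}, respectively.

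Now let $f=(L_u-z)^{-1}g\in H^1_+$, $h=\Pi_-(uf)$ and $y=(D-z)^{-1}h$. Then $(D-u-z)f=g-h$, so that
\[
f=\widetilde Rg-y-\widetilde R(uy).
\]
On the Fourier support of $h$ we have $|\xi-z|\ge|\xi|+k$. Therefore, by~\eqref{eq:four},
\[
\norm y_{\frac12,k}\le\norm{uf}_{-\frac12,k}\lesssim k^{-\delta}[g]+k^{-\delta}\norm y_{\frac12,k}.
\]
For large $k$ the last term can be absorbed. It follows that
\[
\norm{f-\widetilde Rg}\le\norm y+[uy]\lesssim k^{-\delta}\norm y_{\frac12,k}\lesssim k^{-2\delta}[g].
\]
Finally $[g]^2\lesssim\sum_l(1+|k-l|)^{-1}\norm{\Box_l(e^{-iF}g)}^2\lesssim\norm g_{M_{2,p}}^2$, by H\"older's inequality, $p<\infty$ and Lemma~\ref{lem:exp}.
\end{proof}

\begin{proposition}\label{prop:modnorm}
For each $r>0$ there is an integer $K$ such that, for all $u\in L^2_\R$ with $\norm u_{H^s}\le r$ and all $g\in L^2_+$,
\begin{equation}\label{eq:modnorm}
\norm g_{M_{2,p}}\sim\norm g_{H^{-1/2}}+\Big(\sum_{k\ge K}\norm{(L_u-k-i)^{-1}g}^p\Big)^{\frac1p}.
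\end{equation}
\end{proposition}

\begin{proof}
Let $\phi=e^{-iF}g$, so that $\norm\phi_{M_{2,p}}\sim\norm g_{M_{2,p}}$ by Lemma~\ref{lem:exp}. Put $\beta_k=\norm{(L_u-k-i)^{-1}g}$ and $\tilde\beta_k=\norm{(D-k-i)^{-1}\phi}$. Lemma~\ref{lem:compare} gives, for $K\ge K_0$,
\[
\norm{\beta-\tilde\beta}_{\ell^p(k\ge K)}\lesssim K^{\frac1p-2\delta}\norm g_{M_{2,p}}.
\]
We also have $\norm{\Box_k\phi}^2\lesssim\tilde\beta_k^2\lesssim\sum_l(1+|k-l|)^{-2}\norm{\Box_l\phi}^2$. By Young's inequality in $\ell^{p/2}$, the right-hand side of~\eqref{eq:modnorm} is thus $\lesssim\norm g_{M_{2,p}}$.

For the converse we must also bound $\Box_k\phi$ for $k<K$. Split $g$ at frequency $2K$. The part with frequencies in $[0,2K)$ has $L^2$ norm $\lesssim K^{1/2}\norm g_{H^{-1/2}}$. By~\eqref{eq:exp} the other part contributes $\lesssim K^{-\delta}\norm g_{M_{2,p}}$ in $\ell^p(k<K)$. Altogether,
\[
\norm g_{M_{2,p}}\lesssim\norm\beta_{\ell^p(k\ge K)}+K^{\frac12}\norm g_{H^{-1/2}}+\big(K^{-\delta}+K^{\frac1p-2\delta}\big)\norm g_{M_{2,p}},
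\]
with a constant independent of $K$. Since $2\delta>\frac1p$ and $\norm g_{M_{2,p}}<\infty$, the last term can be absorbed for large $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:modulation}]
Let $u\in L^2_\R$ with $\norm u_{H^s}\le r$, and $v=\Phi_\psi(u)$. By Lemma~\ref{lem:apriori}, Proposition~\ref{prop:modnorm} applies to $u$ and $v$ with the same $K$. By~\eqref{eq:group} the sum in~\eqref{eq:modnorm} is the same for $(u,g)$ and $(v,Wg)$, and $W$ is bounded on $H^{-1/2}_+$. Hence
\[
\norm{W_{u,\psi}g}_{M_{2,p}}\lesssim\norm g_{M_{2,p}},\qquad g\in L^2_+,
\]
uniformly in $\psi$. By strong convergence in $L^2\subset M_{2,p}$ this extends to all $u\in H^s_\R$ with $\norm u_{H^s}\le r$, and by density to all $g\in\Pi M_{2,p}$. Taking $g=u_+$ gives the a-priori bound.

If $u_j\to u$ in $M_{2,p}$ and $t_j\to t$, the corresponding operators $W_j$ are uniformly bounded on $\Pi M_{2,p}$ and converge strongly to $W$ on the dense subspace $L^2_+$. So $W_j\Pi u_j\to W\Pi u$ in $M_{2,p}$.
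\end{proof}

\section{Proofs of ill-posedness results}\label{sec:ip}

Below the endpoint we use concentrating solitons, as in~\cite{BL}. At the endpoint we use that $L_u$ can have a negative eigenvalue even when $u$ is small in $\dot H^{-1/2}$. A similar mechanism underlies the result on the torus in~\cite{GKT}. On the line the eigenvalue produces a soliton, which does not belong to $\dot H^{-1/2}$.

We note first that~\eqref{eq:key} implies
\begin{equation}\label{eq:translation}
W_{u,\psi+c}f=(W_{u,\psi}f)(\cdot+c),\qquad c\in\R .
\end{equation}
The next lemma extracts the soliton from the explicit formula, as was done for the BO equation in~\cite{GGM}. The identity~\eqref{eq:wu} in its proof is due to Wu~\cite{Wu}, see also~\cite{Sun}.

\begin{lemma}\label{lem:soliton}
Let $\varphi$ be a real Schwartz function such that $L=L_\varphi$ has an eigenvalue $\mu<0$, and let $\psi=\psi_n-\psi_n(\mu)$. Then there is $\gamma\in\C$ with $\im\gamma<0$ such that
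\[
\Pi\Phi_{\tau\psi}(\varphi)\rightharpoonup\frac i{x-\gamma}\quad\text{in $L^2$ as }|\tau|\to\infty .
\]
\end{lemma}

\begin{proof}
Let $Le=\nu e$ with $\nu\ne0$. Then $e\in H^\infty_+$, and $(\xi-\nu)\hat e(\xi)=\widehat{\varphi e}(\xi)$ for $\xi>0$. The right-hand side is a Schwartz function. If $\nu>0$ it vanishes at $\nu$, because $\hat e\in L^2$. In either case $e\in\cD^\infty$. From $\ip{[G,L]e}e=0$ and~\eqref{eq:GL} we get
\begin{equation}\label{eq:wu}
2\pi\norm e^2=I(e)\ip{\varphi_+}e=-\nu|I(e)|^2 .
\end{equation}
So $L$ has no positive eigenvalues. Its negative eigenvalues are simple, as $I$ is injective on each of their eigenspaces. The real roots of $\psi$ lie in $\{\mu,-\mu\}$, and hence $\ker\psi(L)=\C e$, where now $Le=\mu e$ and $\norm e=1$.

Write $A_\tau$ and $W_\tau$ for the operators belonging to $\varphi$ and $\tau\psi$. For $g\in\mathcal C_\varphi$ we have $\tau\psi(L)g=(G-z)g-(A_\tau-z)g$, so~\eqref{eq:key} gives $(W_\tau\psi(L)g)(z)=O(|\tau|^{-1})$. The operator $\psi(L)R_\varphi(\kappa)^n$ is bounded and self-adjoint with kernel $\C e$, so $\psi(L)\mathcal C_\varphi$ is dense in $e^\perp$. Therefore $W_\tau f\rightharpoonup0$ for all $f\perp e$.

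Let $\gamma=\ip{Ge}e$, so that $\im\gamma=-\frac1{4\pi}|I(e)|^2<0$. Then $(A_\tau-z)e=(\gamma-z)e+f$, where $f=Ge-\gamma e\perp e$. By~\eqref{eq:key},
\[
(W_\tau e)(z)\to\frac{I(e)}{2\pi i(\gamma-z)} .
\]
Since $\varphi_+-\ip{\varphi_+}ee\perp e$, identity~\eqref{eq:wu} now gives $(W_\tau\varphi_+)(z)\to i/(z-\gamma)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ill}]
\emph{The case $s<-\frac12$.} For $c>0$ let $q_c(x)=\frac{2c}{1+c^2x^2}$, so that $\hat q_c(\xi)=2\pi e^{-|\xi|/c}$. On the Fourier side one checks that $G\Pi q_c=-\frac ic\Pi q_c$ and $L_{q_c}\Pi q_c=-\frac c2\Pi q_c$. Hence~\eqref{eq:key} gives
\[
S_n(t)q_c=q_c\big(\cdot+t\psi_n(-\tfrac c2)\big).
\]
As $c\to\infty$, $q_c$ converges in $H^s$ to $2\pi$ times the Dirac mass, while $|t\psi_n(-\frac c2)|\to\infty$. So $S_n(t)q_c$ tends to zero weakly in $H^s$ but not in norm, and it cannot converge.

\emph{The case $s=-\frac12$.} Fix $\eps>0$. For large $\rho$ define $f$ by $\hat f(\xi)=\xi^{-1}1_{[1,\rho]}(\xi)$. Then $\ip{Df}f=\frac1{2\pi}\log\rho$. For $1\le\xi\le\rho/2$,
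\[
\widehat{|f|^2}(\xi)\ge\frac1{2\pi}\int_1^\xi\frac{\dd\eta}{(\xi+\eta)\eta}\ge\frac{\log\xi}{4\pi\xi},
\]
and so $\norm{|f|^2}_{\dot H^{1/2}}\gtrsim(\log\rho)^{3/2}$. If $\rho$ is large enough, duality and density provide a real Schwartz function $\varphi$ with
\[
\norm\varphi_{\dot H^{-1/2}}\le\eps\qquad\text{and}\qquad\int\varphi|f|^2\dd x>\ip{Df}f .
\]
Thus $L_\varphi$ has negative spectrum. As $T_\varphi(D+1)^{-1}$ is Hilbert--Schmidt, the essential spectrum is $[0,\infty)$, and Lemma~\ref{lem:soliton} applies.

Let $\varphi_N(x)=N\varphi(Nx)$. Then $\norm{\varphi_N}_{H^{-1/2}}\le\eps$. Put $v_N=\Phi_{N^{n+1}t\psi}(\varphi)$, with $\psi$ as in Lemma~\ref{lem:soliton}. By scaling, uniqueness and~\eqref{eq:translation}, the function $S_n(t)\varphi_N$ is a translate of $Nv_N(Nx)$. For every $\vartheta>0$, weak lower semicontinuity therefore gives
\begin{align*}
\liminf_{N\to\infty}\norm{S_n(t)\varphi_N}_{H^{-1/2}}^2&=\liminf_{N\to\infty}\frac1\pi\int_0^\infty\frac{|\hat v_N(\eta)|^2}{N^{-1}+\eta}\dd\eta\\
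&\ge4\pi\int_0^\infty\frac{e^{-2|\im\gamma|\eta}}{\vartheta+\eta}\dd\eta .
\end{align*}
The last integral diverges as $\vartheta\to0$. So $\norm{S_n(t)\varphi_N}_{H^{-1/2}}\ge\eps^{-1}$ for large $N$. Taking $\eps=1/j$ yields the sequence $u_j$. Since $S_n(t)0=0$, there is no continuous extension.
\end{proof}

\appendix
\section{The first few BO hierarchy equations}\label{sec:appendix}

For reference we write out~\eqref{eq:bon} for small $n$. These expressions are not used in the proofs. Compare~\cite{Gassot,GH} for $n=2$ and, up to sign conventions, \cite{Tanaka} for $n=3$.
\begin{enumerate}
\item $n=0$. The transport equation $u_t=u_x$.
\item $n=1$. The BO equation $u_t=\partial_x(|D|u-u^2)$.
\item $n=2$. The third-order equation
\[
u_t=\partial_x\Big(-u_{xx}-\tfrac32u|D|u-\tfrac34|D|(u^2)+u^3\Big).
\]
\item $n=3$. The fourth-order equation
\begin{align*}
u_t=\partial_x\Big(&|D|^3u+3uu_{xx}+\tfrac32u_x^2-\tfrac12(|D|u)^2-|D|(u|D|u)\\
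&+2u^2|D|u+u|D|(u^2)+\tfrac23|D|(u^3)-u^4\Big).
\end{align*}
\end{enumerate}

\end{document}
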